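\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\1}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\sI}{\mathsf{I}}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}

\title{Heat equation for a Hamiltonian chain of oscillators\\ with Kac potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a translation invariant Hamiltonian chain of anharmonic oscillators that interact through a Kac potential while they bounce on a stiff elastic wall. There is no noise, disorder or forcing. We prove that the empirical measure converges for all times to the solution of a Vlasov-type equation whose boundary condition involves collisions of any number of oscillators. For a small but fixed coupling, we then prove that the energy follows a nonlinear heat equation in the diffusive scaling, with no smallness assumption on the temperature variations. Collisions become neither rare nor weak in these limits, and all their orders enter the formula for the conductivity.
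\end{abstract}

\section{Model and results}

\subsection{Introduction}

A chain of oscillators is the simplest mechanical model of a solid, and one would like to show that its energy obeys the heat equation on large scales \cite{BLR}. This is false for harmonic chains \cite{RLL} and open for fixed anharmonic Hamiltonians. Most rigorous results add an energy conserving noise; see \cite{BBJKO,KOS} for harmonic chains and \cite{OS} for equilibrium fluctuations of anharmonic ones. Fernandez Montero \cite{FM} proposed to use Kac potentials. Each of the $N$ oscillators interacts with those within a distance of order $\ell N$, and one lets $N\to\infty$ and then $\ell\to0$. With random exchanges of velocity, the first limit gives a Vlasov-type equation. The second one, at times of order $\ell^{-2}$, gives the linear heat equation when the interaction is harmonic and the pinning is homogeneous of degree two. In that result the energy is carried by the noise alone.

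For deterministic dynamics, the usual strategy is to make the interaction weak or the collisions rare, so that a Markov process or a Boltzmann equation appears. This is the programme of Gaspard and Gilbert \cite{GG,BGNST}, and the weak coupling step was carried out for finite systems in \cite{DL}. For dilute gases, Lanford's theorem \cite{Lan} has been extended to long times \cite{DHM1,DJW,OAI}, and Fourier's law has been obtained near equilibrium \cite{BGS,DHM2}. In another direction, Canestrari, Liverani and Olla \cite{CLO} derived the linear heat equation for the mean energy of a harmonic chain driven by a fast chaotic external field.

Here we carry out the scheme of \cite{FM}, with the same two limits and the same time scale, for an isolated Hamiltonian chain. The only randomness is in the initial condition. Each oscillator exchanges a finite fraction of its energy within a bounded number of periods, uniformly in $N$ and $\ell$, and collisions of all orders survive in the limit. We obtain a law of large numbers, local equilibrium, and a nonlinear heat equation. Its conductivity is a convergent series in the coupling, of which a Boltzmann equation would give only the first term. For gases the analogous series is expected to diverge \cite{DC}.

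The interaction is of a particular kind: it acts on one side of the rest position, and its stiffness grows with its range. The case of a fixed Hamiltonian with finite range remains open.

\subsection{Model and notations}

Oscillator $i\in\Z/N\Z$ sits at $r^i=i/N\in\T=\R/\Z$, and has displacement $X^i\in\R$ and velocity $V^i\in\R$. Fix $\ell\in(0,1/2)$ and a coupling $\lambda>0$. Two points of $\T$ are \emph{neighbours} if their distance is at most $\ell$. We write $j\sim i$ if $r^j$ and $r^i$ are neighbours, which includes $j=i$. With $x_\pm=\max(\pm x,0)$, the Hamiltonian is
\begin{equation}\label{ham}
\mathcal H=\sum_{i=1}^N\calE^i,\qquad
\calE^i=\frac12|V^i|^2+U(X^i_+)+\frac1{2\delta^2}\sum_{j\sim i}X^i_-X^j_-,\qquad \delta=\frac{\lambda}{\ell N}.
\end{equation}
One may picture a row of hammers, held by anharmonic springs, that strike a common elastic wall at $x=0$. We assume:
\begin{enumerate}[label=\textbf{(H\arabic*)}]
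\item\label{H1} $U\in C^2([0,\infty))$, $U(0)=0$, and $U'(x)/x$ is strictly monotone and lies between two positive constants.
\end{enumerate}
An example is $U(x)=x^2/2+\sqrt{1+x^2}-1$.

The motion alternates \emph{flights}, where $X^i>0$, and \emph{contacts}, where $X^i<0$. A contact begins with an \emph{arrival} and ends with a \emph{departure}. A flight of energy $E=U(A)$ lasts
\[
P(E)=\sqrt2\int_0^1\Big(\int_\xi^1\frac{U'(A\zeta)}{A\zeta}\,\zeta\,d\zeta\Big)^{-1/2}d\xi .
\]
By \ref{H1}, $P$ is strictly monotone, $P_0:=\inf P>0$ and $P_1:=\sup P<\infty$. We describe a point $(x,v)$ with $x>0$ by its energy $E$ and by the time $a\in(0,P(E))$ left before the next arrival. Then $dx\,dv=da\,dE$. We call $z=(r,E)\in\calZ=\T\times(0,\infty)$ a \emph{mark}.

In the time $s=t/\delta$, the depths $y_i=X^i_-/\delta$ satisfy
\begin{equation}\label{contact}
\ddot y_i=-\sum_{j\sim i}y_j\qquad\text{while }y_i>0 .
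\end{equation}
Let $m$ oscillators with marks $z_1,\dots,z_m$ arrive at times $s_1,\dots,s_m$, follow \eqref{contact}, and never come back. The \emph{scattering map} $S$ sends $(s_j,z_j)_{j\le m}$ to the departure times and the outgoing marks. It does not change the positions $r_j$.

\begin{Lem}\label{Lscat}
\begin{enumerate}[label=(\roman*)]
\item A contact with incoming energy $E_j$ lasts at most $\pi$, ends with a nonzero speed, and satisfies $y_j\le\sqrt{2E_j}$. The chain has a unique global motion from any configuration in which all the oscillators are in flight.
\item For fixed positions, $S$ is a bijection of $(\R\times(0,\infty))^m$ that preserves the Lebesgue measure and the total energy. It commutes with time translations and with the multiplication of all the energies by a constant. Its inverse is obtained by reversing time.
\item If the oscillators form two groups, and no two neighbours from different groups arrive within $\pi$ of each other, then $S$ acts on each group separately.
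\end{enumerate}
\end{Lem}

A \emph{burst} is a maximal set of arrivals whose consecutive times differ by at most $\pi$, that is by at most $\pi\delta$ in the original time. Its \emph{window} $\calV$ is the set of times within that distance of one of its arrivals.

Put $\Lambda=N\delta=\lambda/\ell$. Given a nonnegative $g\in L^1(\calZ)$, take a Poisson process on $\R\times\calZ$ with intensity $\Lambda g(z)\,ds\,dz$ and add the point $(0,z)$. The burst of this point is almost surely finite. Apply $S$ to it and let $z^*$ be the outgoing mark of the added point. The \emph{collision operator} $\calG$ is defined by
\[
\int\psi\,\calG[g]\,dz=\int\E[\psi(z^*)]\,g(z)\,dz .
\]
By \eqref{Gk} below, $\calG[g]$ is a nonnegative function, and it has the same integral as $g$. The limit equation for the flux $g(a,z)$ of arrivals at time $a$ is
\begin{equation}\label{kin}
g(a,z)=f_0(a,z)\quad\text{for }0<a<P(E),\qquad g(t+P(E),z)=\calG[g(t,\cdot)](z)\quad\text{for }t>0 .
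\end{equation}
It is solved uniquely, one interval of length $P_0$ after another. Let $\mu_t$ be the measure on $\T\times\{x>0\}$ with density $g(t+a,r,E)$ in the coordinates $(r,a,E)$. Its mass is constant. In the variables $(x,v)$, equation \eqref{kin} says that the density of $\mu_t$ solves
\[
\partial_tf+v\,\partial_xf-U'(x)\,\partial_vf=0\qquad (x>0),
\]
and that its outgoing trace at $x=0$ is the image by $\calG$ of its incoming trace.

\subsection{Results}

We make the following assumption on the initial condition.
\begin{enumerate}[label=\textbf{(H\arabic*)},start=2]
\item\label{H2} At time $0$ the oscillators are independent and in flight, and oscillator $i$ has density $f_0(a,r^i,E)$. For each $r$, $f_0(\cdot,r,\cdot)$ is a probability density on $\{0<a<P(E)\}$. It is continuous in $(a,r)$ for each $E$, and $f_0\le A_0e^{-bE}$ for some $A_0,b>0$.
\end{enumerate}
Let $\mu^N_t=\frac1N\sum_i\delta_{(r^i,X^i_t,V^i_t)}$, and let $d_{BL}$ be the bounded Lipschitz distance.

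\begin{Thm}\label{Tkin}
Assume \ref{H1} and \ref{H2}. For all $\lambda>0$, $\ell\in(0,1/2)$ and $\bar t<\infty$,
\[
\lim_{N\to\infty}\E\Big[\sup_{t\le\bar t}d_{BL}(\mu^N_t,\mu_t)\Big]=0 .
\]
\end{Thm}

At temperature $T=1/\beta$, the Gibbs density, the mean energy and the frequency of impacts are
\[
M_\beta(E)=\frac{e^{-\beta E}}{Z_\beta},\quad Z_\beta=\int e^{-\beta E}P\,dE,\qquad e(T)=\int EM_\beta P\,dE,\qquad \nu(T)=\int M_\beta\,dE=\frac T{Z_\beta}.
\]
Consider $m$ arrivals $(s_j,u_j,E_j)$ with $u_j\in\R$, where $i$ and $j$ are neighbours if $|u_i-u_j|\le1$. For $i\in I\subset\{1,\dots,m\}$, let $E^I_i$ be the outgoing energy of $i$ when only the oscillators of $I$ are present. With $s_1=u_1=0$, define
\begin{equation}\label{kappam}
\kappa_m=-\frac1{m!}\int\Big(\sum_I(-1)^{m-|I|}\sum_{i\in I}u_iE^I_i\Big)\Big(\sum_{j}u_jE_j\Big)\prod_{j=1}^me^{-E_j}dE_j\prod_{j=2}^mds_j\,du_j .
\end{equation}
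We shall see that $|\kappa_m|\le C^m$ and $\kappa_2>0$. For small $\lambda$, the conductivity
\begin{equation}\label{kappa}
\kappa(T)=\sum_{m\ge2}\kappa_m\lambda^{m-1}\nu(T)^m
\end{equation}
is therefore smooth and positive. Given a smooth positive $T_0$ on $\T$, the equation
\begin{equation}\label{heat}
\partial_\tau e(T)=\partial_r\big(\kappa(T)\,\partial_rT\big),\qquad T(0,\cdot)=T_0,
\end{equation}
has a unique global smooth solution, which stays between $\min T_0$ and $\max T_0$ \cite{LSU}. Let $\mathcal M_\tau$ be the local Gibbs measure on $\T\times\{x>0\}$, with density $M_{1/T(\tau,r)}(E)$.

We start from the local Gibbs density $M^0(r,E)=M_{1/T_0(r)}(E)$, corrected so that it satisfies the boundary condition at the wall:
\begin{equation}\label{init}
f_0(a,z)=M^0(z)+\Big(1-\frac{P(E)-a}{P_0}\Big)_+\big(\calG[M^0]-M^0\big)(z).
\end{equation}
The correction is of order $\ell^2$ in total variation at each site.

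\begin{Thm}\label{Theat}
Assume \ref{H1} and let $0<T_-<T_+$. There is $\lambda_0>0$ with the following property. For every $\lambda\le\lambda_0$, every smooth $T_0:\T\to[T_-,T_+]$ and every $\tau_0<\infty$, there is $K$ such that, for all small enough $\ell$, the chain started from \eqref{init} satisfies
\begin{equation}\label{loceq}
\limsup_{N\to\infty}\E\Big[\sup_{\tau\le\tau_0}d_{BL}\big(\mu^N_{\tau\ell^{-2}},\mathcal M_\tau\big)\Big]\le K\ell^2
\end{equation}
and, for every continuous $G:\T\to\R$,
\begin{equation}\label{energy}
\limsup_{N\to\infty}\E\bigg[\sup_{\tau\le\tau_0}\Big|\frac1N\sum_{i=1}^N\calE^i_{\tau\ell^{-2}}\,G\Big(\frac iN\Big)-\int_\T e(T(\tau,r))\,G(r)\,dr\Big|\bigg]\le K\ell^2\|G\|_\infty .
\end{equation}
\end{Thm}

The main difficulty in Theorem \ref{Tkin} is to reach arbitrary times. We use backward trees, as in \cite{Lan}, and we discard large clusters in each time layer, as in \cite{DHM1}. Two features of \eqref{ham} make the argument short. A contact lasts at most $\pi\delta$ whatever the other oscillators do, while a flight lasts at least $P_0$. Errors therefore spread by a bounded factor in each layer. Moreover, the anharmonicity of $U$ separates the return times of oscillators that have met. The proof is in Section \ref{S2}.

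For Theorem \ref{Theat}, we must control a delay equation with many-body collisions over a time $\ell^{-2}$. In Section \ref{S3} we expand $\calG$ in clusters, in the manner of the kinetic theory of dense gases \cite{Coh}, and show that it is almost a contraction near local equilibrium. In Section \ref{S4} we combine this with a Hilbert expansion, as in \cite{Caf}. Appendix \ref{A} contains the estimates on binary collisions.

\section{Kinetic limit}\label{S2}

In this section $\lambda$ and $\ell$ are fixed. Let $\calG^k[g]$ be the part of $\calG[g]$ that comes from bursts of at most $k$ points. The Mecke formula \cite{LP} and the change of variables $S$ give
\begin{equation}\label{Gk}
\calG^k[g](z)=\sum_{m=1}^k\frac{\Lambda^{m-1}}{(m-1)!}\int\chi(s')\,e^{-\Lambda|\calV(s')|\,\|g\|_1}\prod_{j=1}^mg(z'_j)\prod_{j=2}^mds_j\,dz_j .
\end{equation}
Here $(s'_j,z'_j)_{j\le m}=S^{-1}\big((0,z),(s_2,z_2),\dots,(s_m,z_m)\big)$, and $\chi(s')$ is the indicator that the times $s'_j$ form one burst. We used that $S$, which commutes with time translations, also preserves the Lebesgue measure on time differences and energies. The map $\calG^k$ is continuous on nonnegative $L^1$ functions, does not increase the integral, and $\calG^k[g]\uparrow\calG[g]$.

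Let $t_n=nP_0$ and $\sI_n=[t_n,t_{n+1})$. Each oscillator has at most one arrival in $\sI_n$. Given integers $\bk=(k_0,k_1,\dots)$, we define a \emph{truncated system} with the same initial condition as the chain. At step $n$, each living oscillator has a state $\xi=(a,E)$, its next arrival, with $a-P(E)<t_n\le a$. To pass to step $n+1$:
\begin{itemize}
\item group into bursts the living oscillators with $a\in\sI_n$, and leave the others unchanged;
\item delete every burst that has more than $k_n$ members or an arrival in $[t_{n+1}-\pi\delta,t_{n+1})$;
\item scatter the remaining bursts by $S_\delta$, the map $S$ in the original time. An oscillator that departs at time $d$ with energy $E$ gets the state $(d+P(E),E)$. Note that $d\in\sI_n$.
\end{itemize}
Let $g^\bk$ solve \eqref{kin} with $\calG$ replaced by $\calG^{k_n}$ for $t\in\sI_n$. Formula \eqref{Gk} defines it at every point. Put $g^\bk_n=g^\bk\1_{a-P(E)<t_n<a}$. The proofs of the next two lemmas are given in Section \ref{S22}.

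\begin{Lem}\label{Lchaos}
For every $\bk$, $n$ and bounded continuous $\psi$, as $N\to\infty$,
\[
\frac1N\sum_{i\text{ alive at step }n}\psi(a^i,r^i,E^i)\longrightarrow\int\psi\,g^\bk_n\,da\,dz\qquad\text{in }L^2 .
\]
\end{Lem}

An oscillator is \emph{faithful} at step $n$ if it is alive and its state is its first arrival in $[t_n,\infty)$ for the true dynamics. Let $F_n$ be the number of oscillators that are not faithful, and $D_n$ the number deleted between steps $n$ and $n+1$.

\begin{Lem}\label{Ldamage}
We have $F_0=0$ and $F_{n+1}\le(1+3k_n)F_n+k_n+D_n$.
\end{Lem}

\subsection{Proof of Theorem \ref{Tkin}}

\textit{Step 1: Removing the truncation.} We prove by induction on $n$ that, for every $\epsilon>0$, there are $k_0,\dots,k_{n-1}$ such that
\begin{equation}\label{An}
\int_{\{a-P(E)<t_n\}}|g^\bk-g|\,da\,dz\le\epsilon,\qquad\limsup_{N\to\infty}\frac{\E F_n}N\le\epsilon .
\end{equation}
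This is trivial for $n=0$. To pass to $n+1$, first choose $k_n$ such that
\[
\int_{\sI_n}\big\|\calG[g(t)]-\calG^{k_n}[g(t)]\big\|_1dt\le\epsilon/4 .
\]
Then choose $k_0,\dots,k_{n-1}$ from \eqref{An} with a smaller number $\epsilon'$. The domain of integration in \eqref{An} contains $\sI_n\times\calZ$. By Lemma \ref{Lchaos} with $\psi=1$,
\[
\lim_{N\to\infty}\frac{\E D_n}N=\int_{\sI_n}\Big(\|g^\bk(t)\|_1-\big\|\calG^{k_n}[g^\bk(t)]\big\|_1\Big)dt .
\]
By dominated convergence, $\calG^{k_n}$ acts continuously on nonnegative functions of $L^1(\sI_n\times\calZ)$. Hence, for $\epsilon'$ small enough, this limit is at most $\epsilon/2$ and the first bound of \eqref{An} holds at rank $n+1$. If also $(1+3k_n)\epsilon'\le\epsilon/2$, Lemma \ref{Ldamage} gives the second bound.

\medskip
\textit{Step 2: From arrivals to phase space.} Let $\mathcal A^N$ be the measure that gives mass $1/N$ to each true arrival $(a,r^i,E)$. On $\sI_n\times\calZ$, it differs from the empirical measure of the living states by at most $2F_n/N$ in total variation. By Lemma \ref{Lchaos} and \eqref{An}, $\mathcal A^N$ converges weakly in probability to $g\,da\,dz$ on bounded time intervals. Passing to subsequences, we may assume that the convergence is almost sure.

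An oscillator is in flight at time $t>0$ exactly when it has an arrival with $a-P(E)<t<a$, and its coordinates are then $(a-t,E)$. The limit of $\mathcal A^N$ is absolutely continuous. So whenever $t_N\to t$, the restriction of $\mu^N_{t_N}$ to $\{x>0\}$ converges weakly to $\mu_t$, and so does $\mu_{t_N}$. Since $\mu_t$ has mass one, the fraction of oscillators in contact tends to zero. Thus $d_{BL}(\mu^N_{t_N},\mu_{t_N})\to0$ for every bounded sequence $t_N$, which proves the theorem.\qed

\subsection{Proof of the intermediate lemmas}\label{S22}

\begin{proof}[Proof of Lemma \ref{Lscat}]
Consider a contact that starts at time $0$. While it lasts, $\ddot y\le-y<0$. Hence $\dot y\sin s-y\cos s$ is nonincreasing on $[0,\pi]$. It vanishes at $0$, so $y$ cannot be positive on all of $(0,\pi]$. Strict concavity gives a nonzero exit speed. The bound on $y$ holds because $\dot y^2+y^2$ does not increase while $\dot y\ge0$. All crossings of $x=0$ are thus transversal, and there are finitely many in a bounded time. Between them the equations are smooth. This proves (i), and (iii) follows because the contacts of neighbours from different groups do not overlap.

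For (ii), continue each $y_j$ by a free motion before its arrival and after its departure. The resulting flow is reversible, positively homogeneous, and conserves energy. Its vector field is divergence free and smooth away from the hyperplanes $\{y_j=0\}$. These are crossed transversally, and the normal component of the field is continuous across them. The flow therefore preserves the Lebesgue measure. For a free motion, $dy\,d\dot y=ds\,dE$, where $s$ is the time at which $y$ vanishes.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Ldamage}]
A faithful oscillator with $a\notin\sI_n$ stays faithful. Consider a burst that is not deleted, and suppose that
\begin{enumerate}[label=(\alph*),nosep]
\item its window is contained in $\sI_n$;
\item all its members are faithful;
\item its window contains no true arrival of an unfaithful oscillator.
\end{enumerate}
Then the only true arrivals in the window are those of its members. By Lemma \ref{Lscat}, their true contacts overlap no other contact and are given by $S_\delta$. So they stay faithful. Condition (a) fails for at most one burst that is not deleted. Each unfaithful oscillator makes (b) fail for at most one burst. It makes (c) fail for at most two, since it has at most one true arrival in $\sI_n$. Each of these bursts has at most $k_n$ members.
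\end{proof}

\begin{proof}[Proof of Lemma \ref{Lchaos}]
\textit{1. A recursion for the marginals.} For a set $I$ of sites, let $\rho_n(\xi_I)$ be the density of the event that these oscillators are alive at step $n$ with states $\xi_I$. Then $\rho_0$ is a product of factors $f_0$.

Let the states $\xi^i=(a^i,E^i)$, $i\in I$, satisfy $a^i-P(E^i)<t_{n+1}\le a^i$. Let $I'$ be the set of $i\in I$ with $a^i-P(E^i)\ge t_n$. These are the oscillators that have just been scattered, with departures $\zeta^i=(a^i-P(E^i),E^i)$. Put $I''=I\setminus I'$. Then
\begin{equation}\label{rec}
\rho_{n+1}(\xi_I)=\sum_{J}\int d\zeta_J\;\chi\sum_{J'}(-1)^{|J'|}\int_{(\calV\times(0,\infty))^{J'}}\rho_n\big(\xi_{I''},S_\delta^{-1}\zeta_{I'\cup J},\eta_{J'}\big)\,d\eta_{J'} .
\end{equation}
Here $J$ and $J'$ are disjoint sets of sites outside $I$. The factor $\chi$ is the indicator that the arrivals $S_\delta^{-1}\zeta_{I'\cup J}$ lie in $[t_n,t_{n+1}-\pi\delta)$, and that each burst they form meets $I'$ and has at most $k_n$ members. The set $\calV$ is the part of $\sI_n$ covered by their windows.

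Indeed, $J$ is the set of the other members of the bursts of $I'$. The sum over $J'$ expresses, by inclusion and exclusion, that no further living oscillator arrives in $\calV$. The changes of variables have Jacobian one. We use \eqref{rec} to define $\rho_n$ at every point.

We claim that
\begin{equation}\label{apriori}
|\rho_n(\xi_I)|\le\prod_{i\in I}A_ne^{-bE^i},\qquad A_{n+1}=A_n\exp(4\pi\Lambda k_nA_n/b).
\end{equation}
In \eqref{rec}, each time in $\zeta_J$ and $\eta_{J'}$ lies in a set of measure at most $2\pi\delta k_n|I|$, and $S_\delta$ conserves the energy. After taking absolute values, each of the two sums thus contributes at most a factor $\exp(2\pi N\delta k_n|I|A_n/b)$. This proves \eqref{apriori}, and it dominates the series \eqref{rec} uniformly in $N$.

\medskip
\textit{2. Backward trees.} Call a pair $(a,z)\in\R\times\calZ$ an \emph{individual}, with time $a$ and \emph{date} $a-P(E)$. We give it random children as follows. Draw independently two integers $m\ge1$ and $q\ge0$, points $(s_j,z_j)_{2\le j\le m}$, and $q$ further marks. The laws used are fixed, charge every admissible integer, and have everywhere positive densities. The marks of the children are the $q$ further marks and the $m$ marks of $S^{-1}((0,z),(s_2,z_2),\dots,(s_m,z_m))$. The time of each child is the date of its parent. Repeating this independently gives an infinite tree.

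A finite family of individuals is \emph{good} if its positions are distinct, its times are not in $P_0\Z$, and almost surely all the dates in independent trees issued from it are distinct and not in $P_0\Z$. By Fubini's theorem, a good family stays good when some members are replaced by their children, for all values of the integers and almost all values of the other draws.

We claim that, for given times outside $P_0\Z$, almost every choice of marks gives a good family. Give the roots independent marks with positive densities, and condition on all the integers. Since $S$ preserves the Lebesgue measure, an induction shows that the marks of the children of any individual have a joint density.

Next, take any tree whose root mark has a density. The time of the root minus the date of a given descendant is the sum $\Sigma$ of the $P(E)$ along their line. Condition on all the positions and times $s_j$ drawn. Then $\Sigma$ is a function of finitely many energies, those of the root and of the draws, which have a joint density. If they are all multiplied by a constant, so is each energy along the line, by Lemma \ref{Lscat}(ii). As $P$ is strictly monotone, each level set of $\Sigma$ meets each ray at most once. Hence $\Sigma$ has no atom.

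It follows that the dates avoid $P_0\Z$ and that dates in different trees are distinct. The dates of an individual and of one of its descendants differ by at least $P_0$. Finally, suppose that two individuals descend from two different children of one parent. Their dates coincide only if the sums $\Sigma$ in the two subtrees do. This has probability zero when the marks of the two children are independent with positive densities. It therefore has probability zero when they have a joint density. The claim is proved.

\medskip
\textit{3. Passing to the limit.} Let $(a_j,z_j)_{j\le p}$ be good and let $a^N_j\to a_j$. We prove by induction on $n$ that
\begin{equation}\label{conv}
\rho_n\big(\text{sites }\lceil Nr_j\rceil,\ \text{states }(a^N_j,E_j)\big)\longrightarrow\prod_{j=1}^pg^\bk_n(a_j,z_j).
\end{equation}
For $n=0$ this follows from \ref{H2}. At rank $n+1$ we may assume that $a_j-P(E_j)<t_{n+1}<a_j$ for all $j$, since otherwise both sides vanish for large $N$.

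The dates of the members of $I'$ are distinct and interior to $\sI_n$, and a burst in \eqref{rec} lasts at most $k_n\pi\delta$. So for large $N$ each burst contains exactly one member of $I'$, and the windows are disjoint and contained in $\sI_n$. The sets $J$ and $J'$, the indicator $\chi$ and the map $S_\delta^{-1}$ split accordingly. Write the sums over sites as integrals over positions $r$, with site $\lceil Nr\rceil$. Write each new time as $d^i+\delta s$, where $d^i$ is the departure time of the corresponding $i\in I'$. Each new oscillator then carries a factor $N\delta=\Lambda$.

For almost all positions and large $N$, two sites of a burst are neighbours exactly when their positions are. The energies in the argument of $\rho_n$ then do not depend on $N$. This argument converges to the family obtained by replacing each member of $I'$ by its children, which is good for almost all values of the integration variables. We apply the induction hypothesis and dominated convergence.

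The limit is a product over $I$. A member of $I''$ gives $g^\bk(a_j,z_j)$. For a member of $I'$ with date $t$, the sum over $J'$ gives $\exp(-\Lambda|\calV|\,\|g^\bk(t)\|_1)$. The sum over $J$ is then \eqref{Gk}, and equals $\calG^{k_n}[g^\bk(t)](z_j)=g^\bk(a_j,z_j)$. This proves \eqref{conv}.

By \eqref{conv} for $p=1,2$, the claim of part 2 and \eqref{apriori}, the first two moments of the sum in the lemma converge to $\int\psi g^\bk_n$ and to its square.
\end{proof}

\section{The collision operator}\label{S3}

From now on $b=1/T_+$, and inverse temperatures bel to the interval $[1/T_+,1/T_-]$. The constants $C,c$ depend only on $U$ and $T_\pm$. The constants $K$ may also depend on $\lambda$, $T_0$ and $\tau_0$. We take $\ell$ small enough in terms of all these data.

The natural weight $e^{\beta E}$ is too sensitive to $\beta$ at large energies. We replace it by
\[
w_\beta(E)=\exp\big(\beta\min(E,\bar E)+b(E-\bar E)_+\big),\qquad\bar E=\ell^{-1/2},
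\]
and we set $|\phi|_\beta^2=\int w_\beta\phi^2dE$ and $(|\psi|^*_\beta)^2=\int w_\beta^{-1}\psi^2dE$. The weight increases with $\beta$, and $w_\beta\le e^{|\beta-\beta'|\bar E}w_{\beta'}$. Every derivative of $M_\beta$ in $\beta$ has a bounded norm $|\cdot|_\beta$. Since $\log w_\beta$ is concave with slope at least $b$,
\begin{equation}\label{weight}
w_\beta(E_1)\prod_{j\ge2}e^{bE_j}\le w_\beta\Big(\sum_jE_j\Big)\le\prod_jw_\beta(E_j).
\end{equation}

For $m\ge2$, positions $\br=(r_1,\dots,r_m)$ and functions $\psi_j,\phi_j$ of the energy, define
\[
\calC_\br(\psi;\phi)=\int\sum_I(-1)^{m-|I|}\sum_{i\in I}\psi_i(E_i^I)\prod_{j=1}^m\phi_j(E_j)\,dE_j\prod_{j=2}^mds_j\qquad(s_1=0).
\]
Its linearization at $M_\beta$ is $\calC'_{\br,\beta}(\psi;\phi)=\sum_j\calC_\br(\psi;M_\beta,\dots,\phi_j,\dots,M_\beta)$. For a tree $\mathsf t$ on $\{1,\dots,m\}$, let $\1_{\mathsf t}(\br)$ be the indicator that every edge joins two neighbours. There are $m^{m-2}\le e^mm!$ such trees.

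\begin{Lem}\label{Lcluster}
\begin{enumerate}[label=(\roman*)]
\item $|\calC_\br(\psi;\phi)|\le C^m\sum_{\mathsf t}\1_{\mathsf t}(\br)\sum_i|\psi_i|^*_\beta\prod_j|\phi_j|_\beta$ for every $\beta$.
\item $\calC_\br(\psi;\phi)=0$ if $\psi_i=c_i+\theta E$ for all $i$, with the same $\theta$.
\item $\calC_\br(\psi;M_\beta,\dots,M_\beta)=0$. Moreover $\calC'_{\br,\beta}(\psi;\phi)=0$ if $\phi_j=(c_j+\theta E)e^{-\beta E}$ for all $j$, with the same $\theta$.
\end{enumerate}
\end{Lem}

\begin{proof}
Join two arrivals if they are neighbours and their times differ by at most $\pi$. By Lemma \ref{Lscat}(iii), for each $i$ the alternating sum over $I\ni i$ vanishes unless this graph is connected. We bound the indicator of connectedness by a sum over spanning trees. For a given tree, $I$ and $i$, the Cauchy--Schwarz inequality bounds the integral by
\[
\Big(\int\prod_jw_\beta\phi_j^2\Big)^{1/2}\Big(\int\frac{\psi_i(E^I_i)^2}{\prod_jw_\beta(E_j)}\Big)^{1/2},
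\]
where the times differ by at most $\pi$ along the edges. The first factor is $(2\pi)^{(m-1)/2}\prod|\phi_j|_\beta$. In the second, apply $S$ to the variables in $I$. Times now differ by at most $2\pi$ along the edges, and \eqref{weight} gives the bound $(4\pi/b)^{(m-1)/2}|\psi_i|^*_\beta$. This proves (i).

In case (ii), $\sum_{i\in I}\psi_i(E^I_i)=\sum_{i\in I}\psi_i(E_i)$, and the alternating sum of this quantity is zero.

For (iii), let the times belong to a circle of length $R>4\pi m$. There is always a gap longer than $4\pi$ at which to cut the circle, so $S$ is again a measure preserving bijection. The integral of the alternating sum over all $m$ times is $R\,\calC_\br$, because only connected configurations contribute. Now the terms can be integrated separately. The integral of $\psi_i(E^I_i)\prod M_\beta(E_j)$ does not depend on $I\ni i$, so their alternating sum is zero. The second assertion follows by multilinearity and differentiation in $\beta$.
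\end{proof}

We also need the following form of the spectral gap, proved in Appendix \ref{A}. Let $Y$ be the space of functions with $|\phi|_\beta<\infty$ and $\int\phi\,dE=\int E\phi\,dE=0$. It does not depend on $\beta$ or $\ell$.

\begin{Lem}\label{Lbinary}
Let $m=2$ and let $r_1,r_2$ be neighbours. For $\phi_1,\phi_2\in Y$ and $\vartheta\in\R$, the pair $\tilde\phi=(\phi_1,\phi_2+\vartheta E/w_\beta)$ satisfies
\[
\calC'_{\br,\beta}(w_\beta\tilde\phi;\tilde\phi)\le-c\big(|\phi_1|_\beta^2+|\phi_2|_\beta^2+\vartheta^2\big).
\]
\end{Lem}

Fix a profile $\beta(r)$ with Lipschitz constant at most $K$, and write $M(r)=M_{\beta(r)}$. For $h(r,E)$, put
\[
|h|(r)=|h(r,\cdot)|_{\beta(r)},\qquad\|h\|^2=\int_\T|h|(r)^2\,\frac{dr}\ell ,
\]
and let $\langle\cdot,\cdot\rangle$ be the scalar product of $\|\cdot\|$. We decompose orthogonally
\[
h=h^\parallel+h^\perp,\qquad h^\parallel(r,E)=\frac{c(r)+\theta(r)E}{w_{\beta(r)}(E)},\qquad h^\perp(r,\cdot)\in Y .
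\]
Then $|c|+|\theta|\le C|h|$. The dissipation will be measured by
\[
\alpha_h(r,r')=|h^\perp|(r)+|h^\perp|(r')+|\theta(r)-\theta(r')|,\qquad\calN(h)^2=\iint_{|r-r'|\le\ell}\alpha_h^2\,\frac{dr}\ell\frac{dr'}\ell .
\]
Note that $\|h^\perp\|\le\calN(h)\le C\|h\|$.

Integrals over trees are estimated as follows. Let $a_1,\dots,a_m\ge0$ be functions on $\T$. Suppose that each has norm at most one in $L^\infty$ or in $L^2(dr/\ell)$, and at least one of them in $L^2$. Then for every edge $\{i,j\}$ of $\mathsf t$,
\begin{equation}\label{tree}
\int\1_{\mathsf t}(\br)\,\alpha_h(r_i,r_j)\prod_la_l(r_l)\,\frac{dr_l}\ell\le2^m\calN(h).
\end{equation}
To see this, integrate the leaves one after another towards the edge $\{i,j\}$, and then apply the Cauchy--Schwarz inequality. Integration over the neighbours of a point has norm at most $2$ from $L^\infty$ to $L^\infty$, and from $L^2$ to both $L^2$ and $L^\infty$.

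For small $\lambda$ and $g\ge0$ with $\|g-M\|\le1$, we have the expansion
\begin{equation}\label{expansion}
\int\psi\,(\calG[g]-g)\,\frac{dz}\ell=\sum_{m\ge2}\frac{\lambda^{m-1}}{m!}\int\calC_\br\big((\psi(r_j,\cdot))_j;(g(r_j,\cdot))_j\big)\prod_j\frac{dr_j}\ell .
\end{equation}
Indeed, a Poisson process $\Pi$ of finite intensity $\sigma$ satisfies
\[
\E f(\Pi)=\sum_{n\ge0}\frac1{n!}\int\sum_{I\subset\{1,\dots,n\}}(-1)^{n-|I|}f(\xi_I)\,d\sigma^{\otimes n}
\]
for bounded $f$, as one sees by expanding $e^{-\|\sigma\|}$. We apply this to the process defining $\calG$, restricted to $|s|\le R$, and let $R\to\infty$. The tree bounds above dominate the series. Symmetrizing in the $m$ points gives \eqref{expansion}. For signed $g$, we take \eqref{expansion} as the definition of $\calG$.

\begin{Prop}\label{Pcontr}
Let $\lambda\le\lambda_0$, with $\lambda_0$ small depending on $U$ and $T_\pm$. Suppose that $\|g-M\|\le\ell$ and $\|\tilde g-M\|\le\ell$. Then $h=g-\tilde g$ and $h_*=\calG[g]-\calG[\tilde g]$ satisfy
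\[
\|h_*\|^2\le(1+K\ell^2)\|h\|^2-c\lambda\,\calN(h)^2,\qquad\|h_*-h^\parallel\|\le K\big(\calN(h)+\ell\|h\|\big).
\]
\end{Prop}

\begin{proof}
Write $h_*=h+\sum_{m\ge2}B_mh+H$, where $B_m$ is the linearization at $M$ of the $m$-th term of \eqref{expansion}. We test against $\psi=w_{\beta(r)}k$, for a function $k$ with coefficients $c_k,\theta_k$.

Fix $\br$ and a tree with $\1_{\mathsf t}(\br)=1$, and let $\beta=\min_j\beta(r_j)$. We use Lemma \ref{Lcluster}(i) with this $\beta$. The norm $|\cdot|_\beta$ is smaller than each $|\cdot|_{\beta(r_j)}$, and $w_{\beta(r_j)}\le e^{Km\ell\bar E}w_\beta\le2^mw_\beta$. By Lemma \ref{Lcluster}(ii), we may replace $\psi(r_j,\cdot)$ by
\begin{equation}\label{psired}
\psi_j=w_{\beta(r_j)}k^\perp(r_j)+\big(\theta_k(r_j)-\theta_k(r_1)\big)E,\qquad|\psi_j|^*_\beta\le C^m\sum_{e\in\mathsf t}\alpha_k(e).
\end{equation}

\textit{1. The nonlinear terms.} The part of order $m$ in $H$ is a sum of at most $C^m$ terms. Each has one factor $h$ and at least one factor $g-M$ or $\tilde g-M$. The other factors are of the latter kind or equal to $M$. By \eqref{psired} and \eqref{tree},
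\begin{equation}\label{e1}
|\langle k,H\rangle|\le C\ell\,\calN(k)\|h\| .
\end{equation}

\textit{2. The linear terms.} In the norm $|\cdot|_\beta$, we have $M(r_j)=M_\beta+O(Km\ell)$ and
\[
h^\parallel(r_j)=\big(c(r_j)+\theta(r_j)E\big)e^{-\beta E}+O\big(Km\ell\,|h|(r_j)\big),
\]
since the energies above $\bar E$ contribute an exponentially small error. We make these replacements. By Lemma \ref{Lcluster}(iii), what remains is $\calC'_{\br,\beta}(\psi;\phi)$ with
\begin{equation}\label{phired}
\phi_j=h^\perp(r_j)+\big(\theta(r_j)-\theta(r_1)\big)Ee^{-\beta E},\qquad|\phi_j|_\beta\le C\sum_{e\in\mathsf t}\alpha_h(e).
\end{equation}
We bound this main term by the Cauchy--Schwarz inequality in $\br$, and the errors by \eqref{tree}. This gives
\begin{equation}\label{e2}
|\langle k,B_mh\rangle|\le(C\lambda)^{m-1}\calN(k)\big(\calN(h)+K\ell\|h\|\big).
\end{equation}

\textit{3. The binary term.} Take $m=2$ and $k=h$. Let $\tilde\phi$ be the pair of Lemma \ref{Lbinary} built from $h^\perp(r_1)$, $h^\perp(r_2)$ and $\vartheta=\theta(r_2)-\theta(r_1)$. Since $\ell\bar E\to0$, the pairs \eqref{psired} and \eqref{phired} differ from $w_\beta\tilde\phi$ and $\tilde\phi$ by $o(1)\,\alpha_h(r_1,r_2)$ in their respective norms. Lemma \ref{Lbinary} then gives
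\begin{equation}\label{e3}
\langle h,B_2h\rangle\le-c\lambda\,\calN(h)^2+K\ell\,\calN(h)\|h\| .
\end{equation}

By \eqref{e1}, \eqref{e2} and $\calN(k)\le C\|k\|$, we have $\|h_*-h\|\le C\lambda\calN(h)+K\ell\|h\|$. This gives the second bound of the proposition. Using \eqref{e3} for $m=2$ and \eqref{e2} for $m\ge3$,
\[
\|h_*\|^2=\|h\|^2+2\langle h,h_*-h\rangle+\|h_*-h\|^2\le\|h\|^2-(2c\lambda-C\lambda^2)\calN(h)^2+K\ell\,\calN(h)\|h\|+K\ell^2\|h\|^2 .
\]
The first bound follows for $\lambda$ small.
\end{proof}

\section{Energy transport}\label{S4}

We first show that the solution of \eqref{kin} stays close to the local equilibrium given by \eqref{heat}. We then return to the chain.

\subsection{Diffusion equation for the limit measure}

The integrand of \eqref{kappam} is supported on connected configurations, where $|u_j|<m$. The tree bound gives $|\kappa_m|\le C^m$. In the notation of Appendix \ref{A}, the involution property gives
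\[
\kappa_2=-\frac13\int(E'_*-E')E'e^{-E-E'}ds\,dE\,dE'=\frac16\int(E'_*-E')^2e^{-E-E'}ds\,dE\,dE'>0 .
\]
Since $\nu\le1/P_0$, the conductivity \eqref{kappa} is smooth and positive for small $\lambda$. Let $T$ solve \eqref{heat} and put $\beta=1/T$. At time $t$, we write $M(t)=M_{\beta(\ell^2t,\cdot)}$ and use the norms of Section \ref{S3} for the profile $\beta(\ell^2t,\cdot)$. All times are at most $(\tau_0+1)\ell^{-2}$.

\begin{Lem}\label{Lansatz}
There is a function $\bar g$ such that, for all $t$,
\[
\sup_r|\bar g(t)-M(t)|\le K\ell^2,\qquad\sup_r\big|\bar g(t+P,\cdot)-\calG[\bar g(t)]\big|\le K\ell^4 .
\]
Moreover $\sup_r|\calG[M^0]-M^0|\le K\ell^2$, and the density \eqref{init} satisfies \ref{H2}.
\end{Lem}

\begin{proof}
\textit{1. Expansion in $\ell$.} For $u=(u_2,\dots,u_m)$ and positions $r_1=r$, $r_j=r+\ell u_j$, define a multilinear operator $\calG_u$ by
\[
\int\psi\,\calG_u(\phi_1,\dots,\phi_m)\,dE=\frac{\lambda^{m-1}}{(m-1)!}\,\calC_\br(\psi,0,\dots,0;\phi).
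\]
Then \eqref{expansion} reads $\calG[g](r)=g(r)+F_g(\ell)$, where
\[
F_g(\epsilon)=\sum_{m\ge2}\int\calG_u\big(g(r),g(r+\epsilon u_2),\dots,g(r+\epsilon u_m)\big)\,du .
\]
We have $\calG_{-u}=\calG_u$, and $\calG_u=0$ unless all $|u_j|<m$. For every norm $|\cdot|_\beta$, the integral of the operator norm of $\calG_u$ is at most $(C\lambda)^{m-1}$. A connected configuration can wind around the torus only if $m\ge1/(2\ell)$. Up to an exponentially small error, we may thus take $u_j\in\R$ as in \eqref{kappam}, and $\calG_u$ no longer depends on $\ell$.

Suppose that $|g|\le C$ and that four derivatives of $g$ in $r$ are bounded by $K$ in the norm $|\cdot|$. In the $m$-th term, use the smallest value of $\beta$ within distance $m\ell$ of $r$, at the cost of a factor $2^m$. We find that $F_g$ has four bounded derivatives on $[-\ell,\ell]$. It is even, so
\begin{equation}\label{taylor}
F_g(\ell)=F_g(0)+\frac{\ell^2}2F_g''(0)+O(\ell^4).
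\end{equation}
For $g=M$, we have $F_M(0)=0$ by Lemma \ref{Lcluster}(iii). Put $Q=\frac12F''_M(0)$, so that $\calG[M]-M=\ell^2Q+O(\ell^4)$. By Lemma \ref{Lcluster}(ii), $\int(\calG[M]-M)\,dE=\int Q\,dE=0$ at each $r$.

The change of variables in the proof of Lemma \ref{Lcluster}(i) writes $\calG_u(\phi)(E)$ as a sum of integrals of $\prod\phi_j(E'_j)$, with $\sum E_j'=E+\sum_{j\ge2}E_j$. As $M^0\le Ce^{-bE}$, it follows that $\calG[M^0]\le Ce^{-bE}$ and that $\calG[M^0]$ is continuous in $r$. The function \eqref{init} is a convex combination of $M^0$ and $\calG[M^0]$. The integral in $a$ of the coefficient of $\calG[M^0]-M^0$ is $P_0/2$ for every $E$, so \eqref{init} is normalized. This proves the last assertions of the lemma.

\medskip
\textit{2. The energy balance.} Test \eqref{expansion} for $g=M$ with $\psi=\theta(r)E$, where $\theta$ is smooth. By Lemma \ref{Lcluster}(ii), we may replace $\theta(r_i)$ by $\theta(r_i)-\theta(r)=\ell u_i\,\partial_r\theta+O(m^2\ell^2)$. To first order,
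\[
M(r_j)=M(r)\big(1-\ell u_j\,\partial_r\beta\,(E-e)\big).
\]
By Lemma \ref{Lcluster}(iii), the leading contribution comes from the term in $u_jE$. After rescaling the energies by $T$, we recognize \eqref{kappam}:
\[
\int\theta E\,(\calG[M]-M)\,dz=\ell^2\int\partial_r\theta\,\partial_r\beta\;T^2\sum_{m\ge2}\kappa_m\lambda^{m-1}\nu(T)^m\,dr+O(\ell^3).
\]
Hence $\int EQ\,dE=\partial_r(\kappa(T)\partial_rT)$. By \eqref{heat}, $P\,\partial_\tau M-Q$ belongs to $Y$ for all $(\tau,r)$.

\medskip
\textit{3. The corrector.} Let
\[
\calL_\beta\phi=\sum_m\sum_j\int\calG_u(M_\beta,\dots,\phi,\dots,M_\beta)\,du,
\]
with $\phi$ in the $j$-th slot. By symmetry in the $m$ points,
\[
\int\psi\,\calL_\beta\phi\,dE=\sum_m\frac{\lambda^{m-1}}{m!}\int\calC'_{\br,\beta}(\psi,\dots,\psi;\phi,\dots,\phi)\,du .
\]
So $\calL_\beta$ maps $Y$ into $Y$. By Lemmas \ref{Lcluster} and \ref{Lbinary}, $\int w_\beta\phi\,\calL_\beta\phi\,dE\le-c\lambda|\phi|_\beta^2$ on $Y$ for small $\lambda$. By the Lax--Milgram theorem, $\calL_\beta$ is invertible on $Y$, with inverse of norm at most $C/\lambda$. The derivatives of $\calL_\beta$ in $\beta$ are bounded for $|\cdot|_\beta$, uniformly in $\ell$. Hence
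\[
g_2=\calL_\beta^{-1}(P\,\partial_\tau M-Q)
\]
is smooth in $(\tau,r)$, and each of its derivatives is bounded in $|\cdot|_{\beta(\tau,r)}$, uniformly in $\ell$.

Put $\bar g(t)=M(t)+\ell^2g_2(\ell^2t)$. By \eqref{taylor}, $\calG[\bar g]=\bar g+\ell^2(\calL_\beta g_2+Q)+O(\ell^4)$. Since $P\le P_1$, Taylor's formula in time gives $\bar g(t+P)=\bar g(t)+\ell^2P\,\partial_\tau M+O(\ell^4)$. The terms of order $\ell^2$ agree.
\end{proof}

For a function $h(t,z)$, define
\[
\calW_h(t)=\int_\calZ\int_t^{t+P(E)}w_{\beta(\ell^2a,r)}(E)\,h(a,z)^2\,da\,\frac{dz}\ell\ \ge\int_t^{t+P_0}\|h(a)\|^2da .
\]

\begin{Lem}\label{Lstab}
Suppose that, for almost all $t\le t^*$, the functions $g(t)$ and $\tilde g(t)$ are within $\ell$ of $M(t)$ in the norm $\|\cdot\|$, and that $h=g-\tilde g$ satisfies
\[
h(t+P,\cdot)=\calG[g(t)]-\calG[\tilde g(t)]+R(t),\qquad\|R(t)\|\le\varrho .
\]
Then $\calW_h(t)\le K\big(\calW_h(0)+\ell^{-4}\varrho^2\big)$ for $t\le t^*$.
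\end{Lem}

\begin{proof}
The weight at time $t+P(E)$ is at most $1+K\ell^2\min(E,\bar E)$ times the weight at time $t$. Also $\|\sqrt E\,h^\parallel\|\le C\|h\|$. With $h_*$ as in Proposition \ref{Pcontr}, we get for almost all $t$
\[
\calW_h'\le\|h_*+R\|^2-\|h\|^2+K\ell^2\big(\|h\|^2+\bar E\,\|h_*+R-h^\parallel\|^2\big).
\]
We use $\|h_*+R\|^2\le(1+\ell^2)\|h_*\|^2+2\ell^{-2}\varrho^2$ and Proposition \ref{Pcontr}. As $\ell^2\bar E\to0$, the term $-c\lambda\calN(h)^2$ absorbs $K\ell^2\bar E\calN(h)^2$. Therefore $\calW_h'\le K\ell^2\|h\|^2+K\ell^{-2}\varrho^2$. Finally
\[
\int_0^t\|h\|^2\le\calW_h(0)+P_0^{-1}\int_0^t\calW_h ,
\]
and Gronwall's lemma applies, since $\ell^2t^*$ is bounded.
\end{proof}

\begin{Prop}\label{Pdiff}
The solution of \eqref{kin} with initial condition \eqref{init} satisfies $\|g(t)-M(t)\|\le K\ell^{3/2}$ for almost all $t\le(\tau_0+\frac12)\ell^{-2}$.
\end{Prop}

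\begin{proof}
Recall that $\|h\|\le\ell^{-1/2}\sup_r|h|$. By Lemma \ref{Lansatz}, the bound holds on $[0,t_1]$. Suppose that $\|g(t)-M(t)\|\le\ell/2$ on $[0,t_n]$, with $n\ge1$. We prove the bound on $[t_n,t_{n+1}]$ with a constant independent of $n$. For small $\ell$, this closes the induction.

First apply Lemma \ref{Lstab} to $g$ and $\bar g$. Here $\varrho\le K\ell^{7/2}$ and $\calW_h(0)\le K\ell^3$, so
\begin{equation}\label{L2}
\int_{t_n}^{t_{n+1}}\|g(t)-M(t)\|^2dt\le K\ell^3 .
\end{equation}

Next apply it to $g(\cdot+\epsilon)$ and $g$, for small $\epsilon>0$, with $t^*=t_n-\epsilon$ and $\varrho=0$. We claim that $\calW_h(0)\le K\epsilon^2\ell^3$. Indeed, on $[0,P(E)]$ we have $|\partial_ag|\le|\calG[M^0]-M^0|/P_0$ pointwise, with $g(0)=M^0$ and $g(P(E),z)=\calG[M^0](z)$. For $0<a<\epsilon$, Proposition \ref{Pcontr} gives
\[
\big\|g(a+P,\cdot)-\calG[M^0]\big\|=\big\|\calG[g(a)]-\calG[M^0]\big\|\le K\epsilon\ell^{3/2}.
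\]
The claim follows. It is only here that we need the correction in \eqref{init}. Lemma \ref{Lstab} now yields
\[
\int_{t_n-\epsilon}^{t_{n+1}-\epsilon}\|g(t+\epsilon)-g(t)\|^2dt\le K\epsilon^2\ell^3 .
\]
Thus $g$ has a weak time derivative on $(t_n,t_{n+1})$, and $\int\|\partial_tg\|^2dt\le K\ell^3$ on this interval. The same bound holds for $M$, and the norms at the various times of the interval are uniformly equivalent. With \eqref{L2}, the Sobolev inequality in $t$ completes the proof.
\end{proof}

\subsection{Convergence of the energy of the chain}

\begin{proof}[Proof of Theorem \ref{Theat}]
Let $\mathsf e(x,v)=v^2/2+U(x_+)$. By the Cauchy--Schwarz inequality, the integral over $\calZ$ of $(1+E)$ times the absolute value of $h$ is at most $C\ell^{1/2}\|h\|$. Proposition \ref{Pdiff} and the definition of $\mu_t$ thus give
\begin{equation}\label{TV}
\sup_{\tau\le\tau_0}\int(1+\mathsf e)\,d\big|\mu_{\tau\ell^{-2}}-\mathcal M_\tau\big|\le K\ell^2 .
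\end{equation}
Together with Theorem \ref{Tkin}, this proves \eqref{loceq}.

For \eqref{energy}, we may assume that $0\le G\le1$. For every $k$, we have $\calE^i\ge\min(\mathsf e(X^i,V^i),k)$, and $G\min(\mathsf e,k)$ is bounded and uniformly continuous. By Theorem \ref{Tkin} and \eqref{TV}, for all $\tau\le\tau_0$,
\[
\frac1N\sum_i\calE^i_{\tau\ell^{-2}}G(r^i)\ge\int e(T(\tau,r))\,G(r)\,dr-K\ell^2-\epsilon_k-\eta_{N,k}.
\]
Here $\epsilon_k=\sup_\tau\int(\mathsf e-k)_+d\mathcal M_\tau$ tends to $0$ as $k\to\infty$. The random variable $\eta_{N,k}\ge0$ does not depend on $\tau$, and tends to $0$ in $L^1$ as $N\to\infty$. The same bound holds for $1-G$.

The total energy $\frac1N\sum_i\calE^i_t$ is constant. By the law of large numbers at time $0$, it converges in $L^1$ to $\int\mathsf e\,d\mu_0$. By \eqref{TV} and \eqref{heat}, this limit is $\int e(T(\tau,r))\,dr+O(\ell^2)$ for every $\tau$. The lower bound for $1-G$ is therefore an upper bound for $G$. We let $N\to\infty$ and then $k\to\infty$.
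\end{proof}

\appendix

\section{Binary collisions}\label{A}

Let two neighbours, with depths $y$ and $y'$, arrive at times $0$ and $s\in(-\pi,\pi)$ with energies $E$ and $E'$. They depart at times $d$ and $d'$ with energies $E_*$ and $E'_*$. Put $s_*=d-d'$. By Lemma \ref{Lscat} and time reversal, $(s,E,E')\mapsto(s_*,E_*,E'_*)$ is a measure preserving involution of $(-\pi,\pi)\times(0,\infty)^2$. We write $\Delta\Phi=\Phi(E_*,E'_*)-\Phi(E,E')$. By homogeneity, the fraction $p=E/(E+E')$ is transformed by a measure preserving involution $(s,p)\mapsto(s_*,p_*)$ of $(-\pi,\pi)\times(0,1)$. From \eqref{contact},
\begin{equation}\label{work}
E_*-E=-\int y'\dot y=\int\dot y'\,y .
\end{equation}

\textit{1. A fast and a slow oscillator.} Let the incoming speeds be $1$ and $\epsilon\to0$, and let the fast oscillator arrive at time $0$. The depth of the slow one is at most $\epsilon$. So the depth of the fast one is $\sin t+O(\epsilon)$ in $C^1$. It exceeds $t/2$ for $t\le1$, and the contact ends at time $\pi+O(\epsilon)$ with speed $1+O(\epsilon)$.

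Suppose that the slow oscillator arrived at time $-\sigma$, with $0<\sigma<\pi$. At time $t\in[0,1]$, its depth is at most $\epsilon+\epsilon t-t^3/12$ while it is in contact. So it leaves before time $C\epsilon^{1/3}$, and
\begin{equation}\label{edge}
|s_*|\ge\pi-C\epsilon^{1/3}\qquad\text{uniformly in }\sigma .
\end{equation}
Its depth at time $0$ is $\epsilon\sin\sigma$. By concavity, its exit speed is at least $c\,\epsilon^{2/3}\sin\sigma$.

Suppose instead that it arrives at a fixed time $\sigma\in(0,\pi)$. It then meets a force bounded from below. Its contact lasts $O(\epsilon)$ and its depth is $O(\epsilon^2)$. By \eqref{work}, its energy changes by $O(\epsilon^3)$.

By homogeneity, we conclude that for fixed $s\ne0$ and $E'$, as $E\to\infty$,
\begin{equation}\label{dicho}
E_*\to\infty,\qquad E'_*\to\infty\ \text{ if }s<0,\qquad E'_*\to E'\ \text{ if }s>0 .
\end{equation}

\textit{2. A Poincar\'e inequality.} We show that for $\psi\in L^2(0,1)$,
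\begin{equation}\label{poinc}
\inf_{\gamma\in\R}\int_0^1(\psi-\gamma)^2dp\le C\,\mathcal D,\qquad\mathcal D=\iint\big(\psi(p_*)-\psi(p)\big)^2ds\,dp .
\end{equation}
Fix $p_0\in(0,1)$. If $\pi/2\le s<\pi$, the first oscillator is already receding when the second arrives, so $p_*>p$ by \eqref{work}. For $s$ close to $\pi$ it leaves first. Then $p_*$ is smooth in $(s,p)$ by the implicit function theorem, and $p_*\to p$ as $s\to\pi$. Hence $\partial_sp_*(s_0,p_0)\ne0$ for some $s_0$.

Near $(s_0,p_0)$, the map $(s,p)\mapsto(p_*,p)$ is a diffeomorphism. So there are open intervals $J\ni p_0$ and $J'$ such that $\int_J\int_{J'}(\psi(q)-\psi(p))^2dq\,dp$ is bounded by a multiple of $\mathcal D$. The variance of $\psi$ on $J$ is then bounded by a multiple of $\mathcal D$. Covering $[\epsilon,1-\epsilon]$ by finitely many overlapping intervals $J$, we find $\gamma$ such that $\int_\epsilon^{1-\epsilon}(\psi-\gamma)^2\le C_\epsilon\mathcal D$. We may assume that $\gamma=0$.

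By \eqref{edge}, the involution maps $A=(0,\pi)\times(0,\epsilon)$ into $\{|s_*|\ge\pi-C\epsilon^{1/6}\}$. Therefore
\[
\pi\int_0^\epsilon\psi^2\le2\mathcal D+2\iint_A\psi(p_*)^2ds\,dp\le2\mathcal D+C\epsilon^{1/6}\int_0^1\psi^2 .
\]
The same bound holds near $p=1$. Taking $\epsilon$ small proves \eqref{poinc}.

\begin{proof}[Proof of Lemma \ref{Lbinary}]
For any pair $\tilde\phi$, put $k_j=\sqrt{w_\beta}\,\tilde\phi_j$. Then $Z_\beta\,\calC'_{\br,\beta}(w_\beta\tilde\phi;\tilde\phi)$ is a quadratic form in $(k_1,k_2)\in L^2\times L^2$, namely
\[
q=\int\Delta\big(w_\beta\tilde\phi_1(E)+w_\beta\tilde\phi_2(E')\big)\big(\tilde\phi_1(E)e^{-\beta E'}+e^{-\beta E}\tilde\phi_2(E')\big)\,ds\,dE\,dE' .
\]
Let $q_\infty$ be the form in $(k_1,k_2)$ obtained with the weight $e^{\beta E}$. By the involution property,
\[
q_\infty=-\frac12\int(\Delta\Phi)^2,\qquad\Phi=k_1(E)e^{-\beta E'/2}+e^{-\beta E/2}k_2(E') .
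\]

\textit{(a) Coercivity of $q_\infty$.} Let $\mathsf P$ denote averaging over the segments on which $E+E'$ is constant. By \eqref{poinc} on each segment, $q_\infty\le-c\int(\Phi-\mathsf P\Phi)^2dE\,dE'$. This last form is diagonalized by Laguerre polynomials, as in the Tjon--Wu model \cite{Ern}. Let $a_n,a'_n$ be the coefficients of $k_1,k_2$ in the orthonormal basis $\sqrt\beta\,L_n(\beta E)e^{-\beta E/2}$. We have $\int_0^xL_n=xL_n^{(1)}(x)/(n+1)$ and $\int xe^{-x}L^{(1)}_nL^{(1)}_{n'}dx=(n+1)\1_{n=n'}$. Hence
\[
\beta\int(\Phi-\mathsf P\Phi)^2=\sum_{n\ge1}\Big(a_n^2+a_n'^2-\frac{(a_n+a'_n)^2}{n+1}\Big)\ge\frac12(a_1-a'_1)^2+\frac13\sum_{n\ge2}(a_n^2+a_n'^2).
\]
Now take the pair of the lemma. As $\bar E\to\infty$, the functions $1/\sqrt{w_\beta}$ and $E/\sqrt{w_\beta}$ converge in $L^2$ to $e^{-\beta E/2}$ and $Ee^{-\beta E/2}$. Since $\phi_j\in Y$, the coefficients of index $0$ and $1$ of $\sqrt{w_\beta}\,\phi_j$ are $o(1)|\phi_j|_\beta$. The function $Ee^{-\beta E/2}$ has coefficient $-\beta^{-3/2}$ of index $1$, and none of higher index. So $q_\infty\le-c(|\phi_1|_\beta^2+|\phi_2|_\beta^2+\vartheta^2)$ for large $\bar E$.

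\medskip
\textit{(b) The difference $q-q_\infty$ tends to zero in norm.} By the symmetry between the two oscillators, it suffices to consider the terms
\[
\int k_i(X)\,k_1(E)\,\Theta\,ds\,dE\,dE',\qquad\Theta=\Big(\sqrt{w_\beta(X)/w_\beta(E)}-e^{\beta(X-E)/2}\Big)e^{-\beta E'},
\]
where $X$ is one of $E,E',E_*,E'_*$. Note that $\Theta=0$ if $E+E'\le\bar E$. For $X=E$, $\Theta$ vanishes. For $X=E'$, we have $|\Theta|\le2e^{-b(E+E')/2}$, and the Hilbert--Schmidt norm tends to zero.

In the two other cases, let $X'$ be the other outgoing energy, so that $X-E=E'-X'$. The slope of $\log w_\beta$ lies in $[b,\beta]$. So both terms of $\Theta$ are at most $e^{-b(E'+X')/2}$, and
\[
|\Theta|\le C\,|E'-X'|\,e^{-b(E'+X')/2}\,\1_{E+E'>\bar E}.
\]
By the involution, $\int k_i(X)^2|\Theta|\le C\int k_i^2$. By \eqref{dicho} and dominated convergence, $\sup_E\int|\Theta|\,ds\,dE'\to0$ as $\bar E\to\infty$, uniformly in $\beta$. The Cauchy--Schwarz inequality proves (b), and the lemma follows from (a) and (b).
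\end{proof}

\end{document}
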